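# Commensurated subgroups of Poincaré duality groups and a large-scale Hilbert–Smith theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compactly generated locally compact group quasi-isometric to a Poincaré duality group is a Lie group modulo a compact normal subgroup. We also prove that a commensurated subgroup of type FP in a Poincaré duality group is commensurable with a normal subgroup, in every codimension. Along the way we show that type FP over $\mathbb Q$ is a quasi-isometry invariant, and that every group of type FP has finitely generated centre.

## 1. Introduction

A subgroup $H\le\Gamma$ is *commensurated* if it is commensurable with all its conjugates. Finiteness properties and Poincaré duality (PD) are over $\mathbb Z$ unless another ring is named.

Margolis [M1], extending work of Kropholler [K2], proved that if $H$ and $\Gamma$ are of type VFP and $\operatorname{vcd}\Gamma=\operatorname{vcd}H+1$, then $\Gamma$ splits as a graph of groups commensurable with $H$. When $\Gamma$ is a virtual PD group, he showed that every commensurated subgroup of type VFP is a virtual PD group. He showed that it is commensurable with a normal subgroup in codimension one, and also in closed aspherical 3-manifold groups [M1, §7]. We remove these restrictions.

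**Theorem A.** *Let $\Gamma$ be a virtual $PD^n$ group and $H$ a commensurated subgroup of type VFP, with $\operatorname{vcd}H=k$. Then $H$ is commensurable with a normal subgroup $N$, and $\Gamma/N$ is a $PD^{n-k}$ group over $\mathbb Q$.*

The group $BS(1,2)$ shows that Poincaré duality cannot be weakened to duality. Some finiteness condition on $H$ is also needed, since a surface group maps onto $BS(1,2)$.

The underlying result is geometric. *Coarse PD spaces* and the more general *coarse pseudomanifolds* are defined in §2. Every PD group, and so the fundamental group of every closed aspherical manifold, is a coarse PD space. A group $\Gamma$ of type FP is a coarse pseudomanifold as soon as $H^n(\Gamma;\mathbb Z\Gamma)\cong\mathbb Z$ for $n=\operatorname{cd}\Gamma$.

**Theorem B.** *Let $G$ be a compactly generated locally compact group.*

1. *If $G$ is totally disconnected and coarsely equivalent to a coarse pseudomanifold, then $G$ has a compact open normal subgroup.*
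2. *If $G$ is coarsely equivalent to a coarse PD space, then $G/W$ is a Lie group, possibly discrete, for some compact normal subgroup $W$.*

In particular, every PD group is *graphically discrete* in the sense of Margolis–Shepherd–Stark–Woodhouse [MSSW]: every locally finite graph on which it acts geometrically has a compact-by-discrete automorphism group. This was known for special classes, including:

- nilpotent groups [T], lattices in semisimple Lie groups [F, BFS] and lattices in Sol [D];
- fundamental groups of sufficiently pinched negatively curved manifolds [BFS], with related results under a conformal dimension bound in [Mj];
- aspherical 3-manifold groups, and hyperbolic groups with boundary $S^m$ for $m\le3$ [MSSW].

The case $m\ge4$, conjectured in [MSSW], follows from the recently announced proof of the Hilbert–Smith conjecture [O1]. That route needs a boundary which is a manifold. Theorem B needs no boundary and no assumption on curvature or asymptotic dimension. Its proof does not use the Hilbert–Smith conjecture.

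A main difficulty is to show that the groups involved have finite cohomological dimension. For totally disconnected groups, $\operatorname{cd}_{\mathbb Q}$ denotes the rational discrete cohomological dimension of [CW]. The *Schlichting completion* $\Gamma/\!\!/H$ is the closure of the image of $\Gamma$ in $\operatorname{Sym}(\Gamma/H)$. It equals $\Gamma/H$ when $H$ is normal.

**Theorem C.**

1. *A finitely generated group quasi-isometric to a group of type $FP(\mathbb Q)$ is of type $FP(\mathbb Q)$.*
2. *If $H$ is commensurated in $\Gamma$ and both are of type $FP(\mathbb Q)$, then*
$$\operatorname{cd}_{\mathbb Q}(\Gamma/\!\!/H)=\operatorname{cd}_{\mathbb Q}\Gamma-\operatorname{cd}_{\mathbb Q}H .$$

The earlier invariance theorems for cohomological dimension [Ge, S, M2] assume that both groups have finite dimension. Likewise, Fel'dman's formula for normal subgroups [Bi, Theorem 5.5] assumes that the quotient has finite dimension. The new content of Theorem C is this finiteness. It fails over $\mathbb Z$, as $2\mathbb Z\le\mathbb Z$ shows.

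**Corollary D.** *The centre of a group of type FP is finitely generated. Every abelian normal subgroup of a PD group is finitely generated.*

To my knowledge, finite generation of the centre was open even for fundamental groups of closed aspherical manifolds. See [LR] for background.

**Method and credit.** We show that a graph which is a coarse pseudomanifold carries a rational fundamental cycle invariant, up to sign, under all automorphisms. By cocompactness its coefficients have a common denominator. Smith theory then shows that an automorphism fixing a large ball cannot have long orbits elsewhere.

The second step follows ideas of Newman, Smith and Yang [Y], and uses a version of Serre's trick for finite-index subgroups. The use of a common denominator is in the spirit of Kropholler's bound on finite subgroups [K1]. The framework is adapted from [Ro, KK, M1, M2].

The first step rests on the principle that high-dimensional simplices with short consecutive edges are rationally negligible. This descends from Gromov's smoothing inequality [Gr] and is related to [Al]. As I recall it, a form of the principle for discrete groups also underlies the recent proof of the Bass conjecture [O2], and I claim no priority for it. The version needed here allows non-discrete, non-unimodular groups. We prove it in full, using random shifts as in [MPX] and the Moser–Tardos algorithm [MT].

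## 2. Approximations

A *space* is a metric space in which, for each $r$, the balls of radius $r$ have uniformly bounded cardinality. A *graph* is a connected locally finite graph $X$ on which $\operatorname{Aut}X$ has finitely many vertex orbits. We identify it with its vertex set and fix a base point $o$. The ring $R$ is $\mathbb Z$, $\mathbb Q$ or $\mathbb R$.

A *$j$-simplex* is a tuple in $X^{j+1}$. Let $C_j=C_j(X;R)$ be free on the $j$-simplices, with the usual boundary. We augment by $C_{-1}=R$, spanned by the empty tuple.

In degrees $j\ge0$, a *coarse chain* is a possibly infinite combination of simplices of bounded diameter. A *coarse cochain* is a function on simplices which, for each $r$, is nonzero on only finitely many simplices of diameter at most $r$. These pair with each other and define Roe's coarse homology $HX_*$ and cohomology $HX^*$.

A linear map $f:C_j\to C_l$ is *controlled* if for each $r$ there is $r'$ such that, when $\operatorname{diam}\sigma\le r$, every vertex occurring in $f(\sigma)$ is within $r'$ of every vertex of $\sigma$. Controlled maps act on coarse chains and cochains. On a graph, every $\operatorname{Aut}X$-equivariant map is controlled.

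**Definition.** An *approximation* is a controlled chain map $\rho:C_*\to C_*$ that is the identity on $C_{-1}$. It has *dimension $\le n$* if it vanishes above degree $n$. It is *narrow* if the simplices occurring in its image have bounded diameter.

A space has *finite type over $R$* if it has a narrow approximation of finite dimension. A *coarse $n$-pseudomanifold* is a space of finite type over $\mathbb Z$ with $HX^n(X;\mathbb Z)\cong\mathbb Z$ and $HX^j(X;\mathbb Z)=0$ for $j>n$. We call it a *coarse $PD^n$ space* if also $HX^j(X;\mathbb Z)=0$ for $j<n$.

Every approximation has a controlled homotopy to the identity. Writing $\cdot$ for concatenation, it is

$$h(x_0,\dots,x_j)=\sum_{i=0}^j(-1)^i\rho(x_0,\dots,x_i)\cdot(x_i,\dots,x_j),\qquad \partial h+h\partial=1-\rho. \tag{2.1}$$

So if $\rho$ has dimension $\le n$, coarse homology and cohomology vanish above degree $n$. Moreover, for a coarse $n$-cycle $z$ with coefficients in any $R$-module,

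$$z\text{ is a boundary}\iff\rho z=0\iff z=\partial hz. \tag{2.2}$$

We use three standard facts; see [Ro, KK, M2].

- **(F1)** Coarse homology and cohomology are invariant under coarse equivalence. So is the existence of an approximation, or a narrow approximation, of dimension $\le n$: use $f_*\rho f'_*$, where $f,f'$ are coarse inverses.
- **(F2)** For a finitely generated group, $HX^*(\Gamma;R)=H^*(\Gamma;R\Gamma)$. If $P_*$ is a finite projective resolution of $R$ of length $n$, the comparison maps $C_*\to P_*\to C_*$ give a narrow approximation of dimension $\le n$.
- **(F3)** Let $Y$ be a uniformly contractible $n$-dimensional simplicial complex of bounded degree. Comparison with its simplicial chains gives a narrow approximation of dimension $\le n$ on its vertex set, and identifies $HX^*$ with $H_c^*(Y)$.

Let $\rho$ be narrow of dimension $\le n$. Write $\rho(\sigma)=\sum_\tau c_\tau(\sigma)\tau$. Each $c_\tau$ is a coarse cochain, and it is a cocycle when $\tau$ has degree $n$.

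**Lemma 2.1.** *For a linear map $\phi:HX^n(X;R)\to R$, the sum $z_\phi=\sum_\tau\phi[c_\tau]\,\tau$ over $n$-simplices is a coarse cycle. It satisfies $a(z_\phi)=\phi[a]$ for every coarse $n$-cocycle $a$.*

*Proof.* Narrowness makes $z_\phi$ a coarse chain. Since $\partial\rho=\rho\partial$, the coefficient of a simplex $\upsilon$ in $\partial z_\phi$ is $\phi[\delta c_\upsilon]=0$. Also $a(z_\phi)=\phi[a\circ\rho]=\phi[a]$. ∎

**Lemma 2.2.** *Let $X$ be a graph with a narrow approximation $\rho$ of dimension $\le n$, and suppose $HX^n(X;R)=0$. Then $n\ge1$, and there is a narrow approximation of dimension $\le n-1$. If $R=\mathbb Q$ and $\rho$ is $\operatorname{Aut}X$-equivariant, the new approximation can be chosen equivariant.*

*Proof.* If $n=0$, all $c_\tau$ of degree zero vanish, which contradicts preservation of the augmentation. So $n\ge1$.

Choose $r$ such that the subcomplex $C'$ spanned by simplices of diameter $\le r$ contains the image of $\rho$. For each $n$-simplex $\tau$ of $C'$ we have $c_\tau|_{C'}=\delta b_\tau$, with $b_\tau$ a finitely supported cochain on $C'$.

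We may take $b_\tau$ supported within a uniform distance of $\tau$. Indeed, $c_\tau|_{C'}$ is supported within a uniform distance $r'$ of $\tau$. The coboundaries supported within $r'$ of $\tau$ form a finitely generated module, and there are finitely many $\tau$ up to automorphism. In the equivariant case, choose $b_\tau$ for orbit representatives, average it over its finite orbit under the stabiliser of $\tau$, and translate.

Now $b(\sigma)=\sum_\tau b_\tau(\sigma)\tau$ is controlled on $C'_{n-1}$, and $b\partial=\rho$ on $C'_n$. The required approximation is $\rho^2$ below degree $n-1$, is $\rho^2-\partial b\rho$ in degree $n-1$, and is zero above. ∎

In particular, a graph of finite type over $R$ has $HX^j(X;R)\neq0$ for some $j$.

## 3. Equivariant approximations

In this section $X$ is a graph, and "equivariant" refers to $\operatorname{Aut}X$.

**Theorem 3.1.** *If $X$ has finite type over $\mathbb Q$, it has an equivariant narrow rational approximation of dimension at most $\max\{j:HX^j(X;\mathbb Q)\ne0\}$.*

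Call $(x_0,\dots,x_k)$ an *$L$-path* if $d(x_{i-1},x_i)\le L$ for all $i$. We first move all chains onto $L$-paths, with $L$ independent of the degree. We then kill all $L$-paths of one large degree.

**Lemma 3.2.** *If $X$ has finite type over $\mathbb Q$, there are $L$ and an equivariant rational approximation $\lambda$ whose image in every degree lies in the span of the $L$-paths.*

*Proof.* Let $\rho$ have dimension $\le n$, with image simplices of diameter $\le r_0$. Let $r\mapsto\varphi(r)$ be an increasing control function for $\rho$. Put

$$L_1=\max\{r_0,\varphi(0)\},\qquad L_{i+1}=\max\{L_i,\varphi(L_1+\dots+L_i)\}\quad(1\le i\le n),$$

and put $L_i=L:=L_{n+1}$ for $i>n+1$. Let $W_k\subseteq C_k$ be spanned by the tuples with $d(x_{i-1},x_i)\le L_i$ for all $i$. It is invariant under $\operatorname{Aut}X$ and contains $\rho(C_k)$.

We claim that $h(W_k)\subseteq W_{k+1}$. A term of (2.1) has the form $(y_0,\dots,y_i,x_i,\dots,x_k)$ with $i\le n$. Its first $i$ steps have length at most $r_0$. The next has length at most $\varphi(L_1+\dots+L_i)\le L_{i+1}$. The remaining steps are steps of the original tuple, moved one position later. Since $(L_i)$ is nondecreasing, the claim follows.

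Hence every augmented cycle $w\in W_k$ bounds in $W_{k+1}$, because

$$w=\partial\big(hw+\rho(o\cdot w)\big).$$

Define $\lambda$ inductively, starting with $\lambda(x)=x$. For a representative $\sigma$ of each orbit of $(k+1)$-simplices, fill $\lambda(\partial\sigma)$ in $W_{k+1}$. Average the filling over its finite orbit under the stabiliser of $\sigma$, and extend equivariantly. ∎

The next lemma is the Moser–Tardos theorem [MT] in invariant form. We include its proof.

**Lemma 3.3.** *Let $(\xi_y)_{y\in X}$ be independent, identically distributed real random variables. Let $(\mathcal B_x)_{x\in X}$ be an equivariant family of Borel events, where $\mathcal B_x$ depends only on the variables in $B(x,r)$ and has probability at most $\eta$. Suppose $|B(x,2r)|\le D$ for all $x$ and $eD\eta<1$. Then there is an $\operatorname{Aut}X$-invariant probability measure on $\mathbb R^X$ under which almost surely no $\mathcal B_x$ occurs.*

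*Proof.* Give each $y$ an infinite list of independent samples, and start with the first entries. In each round, give the vertices fresh independent priorities, uniform in $[0,1]$. Select $x$ if $\mathcal B_x$ currently holds and $x$ has the least priority in $B(x,2r)$. For each selected $x$, advance every variable in $B(x,r)$ to its next entry. The $r$-balls selected in one round are disjoint.

To a selection of $x$ associate a finite tree with root labelled $x$, as follows. Go backwards through the selections in earlier rounds. When the ball of a selected vertex meets the ball of an existing node, attach that vertex as a child of a deepest such node.

If two nodes have intersecting balls, the earlier selection is deeper. In particular, siblings have distinct labels. At the selection corresponding to a node $v$, a variable $y$ in its ball has been advanced once for each deeper node whose ball contains $y$. So the tree determines the list entries on which each of its events held, and different nodes use disjoint entries. A given tree with $m$ nodes therefore occurs with probability at most $\eta^m$.

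There are at most $\binom{Dm}{m}\le(eD)^m$ possible trees with $m$ nodes. Different selections of $x$ give different trees, since the label $x$ occurs a different number of times. So the expected number of selections of $x$ is at most $\sum_m(eD\eta)^m<\infty$.

Thus every variable almost surely stabilises. If $\mathcal B_x$ held in the limit, $x$ would almost surely be selected infinitely often. The procedure is equivariant, so the law of the limit is invariant. ∎

**Lemma 3.4.** *Let $(a_y)_{y\in B}$ be finitely many affine functions on*
$$\Sigma=\{t\in\mathbb R^k:1\ge t_1\ge\dots\ge t_k\ge0\},$$
*with all partial derivatives in $[-1,1]$. Let the $\xi_y$ be independent, with distribution function $\Phi(u)=\exp(-e^{-\beta u})$, where $\beta>0$. The probability that, for some $t\in\Sigma$, at least $k+1$ indices maximise $\xi_y-a_y(t)$ is at most*
$$\varepsilon_k=\frac{\beta^k(k+1)^{(k+1)/2}}{(k+1)!}.$$

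*Proof.* Fix $T\subseteq B$ with $|T|=k+1$. All its elements are maximisers at $t$ exactly when, for some $s$,

$$\xi_y=s+a_y(t)\quad(y\in T),\qquad \xi_y\le s+a_y(t)\quad(y\notin T).$$

By Hadamard's inequality, the affine map $(s,t)\mapsto(s+a_y(t))_{y\in T}$ has Jacobian at most $J=(k+1)^{(k+1)/2}$ in absolute value. If it is singular, the event has probability zero.

Put $u_y=e^{-\beta(s+a_y(t))}$ and $U=\sum_{y\in B}u_y$. Since $\Phi'(u)=\beta e^{-\beta u}\Phi(u)$, a change of variables bounds the probability for $T$ by

$$J\int_\Sigma\int_{\mathbb R}\beta^{k+1}\Big(\prod_{y\in T}u_y\Big)e^{-U}\,ds\,dt.$$

Sum over $T$, using $\sum_T\prod_{y\in T}u_y\le U^{k+1}/(k+1)!$. As $dU=-\beta U\,ds$, the sum of the inner integrals is at most $\beta^k/(k+1)$. Finally, $\Sigma$ has volume $1/k!$. ∎

For fixed $\beta$, the bound $\varepsilon_k$ tends to zero faster than any exponential.

**Proposition 3.5.** *For every integer $L\ge1$ and all sufficiently large $k$, there is an equivariant real approximation $\theta$ vanishing on all $L$-paths of degree $k$.*

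*Proof.* Replace $d$ by $\lceil d/L\rceil$, so that $L=1$. Let $\Delta\ge2$ bound the sizes of unit balls, and choose $\beta$ with $e^\beta=\Delta^9$. For a finitely supported probability measure $\mu$ on $X$, put

$$a_y(\mu)=\int d(x,y)\,d\mu(x).$$

The measures supported on a path $(x_0,\dots,x_k)$ are $\delta_{x_0}+\sum_it_i(\delta_{x_i}-\delta_{x_{i-1}})$ with $t\in\Sigma$. In these coordinates the $a_y$ satisfy the hypothesis of Lemma 3.4.

Take the $\xi_y$ as in that lemma. Let $\mathcal B_x$ be the event that one of the following holds:

- $|\xi_x|>k$;
- for some $\mu$ supported on a path of degree $k$ starting at $x$, at least $k+1$ points maximise $\xi_y-a_y(\mu)$ over $y\in B(x,4k)$.

Its probability is at most $\eta=2\Delta^{-9k}+\Delta^k\varepsilon_k$. For large $k$ we have $e\Delta^{8k}\eta<1$. Lemma 3.3, with $r=4k$, gives an invariant probability measure on configurations $\xi$ avoiding all $\mathcal B_x$.

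Fix such a $\xi$ and a finite nonempty set $S\subseteq X$. Let $V_y$ be the set of probability measures $\mu$ on $S$ for which $y$ maximises $\xi_y-a_y(\mu)$ over all of $X$. If $\mu\in V_y$ and $x\in S$, then $a_y(\mu)\le2k+a_x(\mu)$, so

$$d(x,y)\le a_x(\mu)+a_y(\mu)\le2k+2\operatorname{diam}S. \tag{3.1}$$

The nonempty $V_y$ are thus finitely many compact convex polytopes covering a simplex. Their nerve $\mathcal N_\xi(S)$ is a contractible simplicial complex with vertices in $X$, and it increases with $S$. If $S$ is the vertex set of a path of degree $k$ starting at $x$, then (3.1) and the failure of $\mathcal B_x$ give $\dim\mathcal N_\xi(S)<k$.

Regard the oriented real chains of these nerves as subcomplexes of $C_*(X;\mathbb R)$, by antisymmetrisation. Define $\theta_\xi$ inductively, starting with the identity in degree $-1$. If $\sigma$ has vertex set $S$, let $\theta_\xi(\sigma)$ be the chain of least Euclidean norm in $\mathcal N_\xi(S)$ with boundary $\theta_\xi(\partial\sigma)$. It exists by contractibility and is unique.

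Then $\theta_\xi$ is a chain map, it vanishes on paths of degree $k$, and $\theta_{g\xi}(g\sigma)=g\theta_\xi(\sigma)$. By (3.1), for fixed $\sigma$ the chain $\theta_\xi(\sigma)$ is a Borel function of $\xi$ taking finitely many values. Let $\theta(\sigma)$ be its expectation. ∎

*Proof of Theorem 3.1.* Take $\lambda$ and $L$ from Lemma 3.2, and then $k$ and $\theta$ from Proposition 3.5. The map $\lambda\theta\lambda$ vanishes in degree $k$. Redefine it to be zero in higher degrees. The result is an equivariant real approximation whose image simplices have diameter at most $kL$.

Apply a $\mathbb Q$-linear retraction $\mathbb R\to\mathbb Q$ to its coefficients. This preserves the chain map equations, equivariance and the support bounds. Now lower the dimension by Lemma 2.2. ∎

## 4. Coarse Smith theory

Fix a prime $p$. To obtain uniform estimates we work with sequences.

A *family* $\mathbf F=(F_i)$ is a sequence of spaces with common bounds on the sizes of balls. A chain of $\mathbf F$ is a sequence of coarse $\mathbb F_p$-chains with a common diameter bound. Two sequences are identified if they agree for all large $i$. Write $\mathcal C(\mathbf F)$ for this complex and $\mathcal H_*(\mathbf F)$ for its homology. Uniform coarse equivalences induce isomorphisms on $\mathcal H_*$.

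Write $\dim\mathbf F\le n$ if the $F_i$ have uniformly controlled integral approximations $\rho$ of dimension $\le n$. These need not be narrow. In that case $\mathcal H_j(\mathbf F)=0$ for $j>n$, and every family of subsets $\mathbf Z\subseteq\mathbf F$ satisfies

$$\dim\mathbf Z\le n,\qquad \mathcal H_n(\mathbf Z)\hookrightarrow\mathcal H_n(\mathbf F). \tag{4.1}$$

To see this, let $\nu:F_i\to Z_i$ be nearest-point maps, ignoring empty $Z_i$. Then $\nu_*\rho$ is an approximation on $Z_i$. By (2.2), an $n$-cycle $z$ of $\mathbf Z$ which bounds in $\mathbf F$ equals $\partial\nu_*hz$.

Let a nontrivial cyclic $p$-group $P$ act isometrically on each $F_i$, not necessarily faithfully. Quotients carry the metric given by the distance between orbits. Let $T\le P$ be the subgroup of order $p$, and put

$$\mathbf Z^b=\big(\{x\in F_i:\operatorname{diam}Tx\le b\}\big)_i .$$

**Proposition 4.1.** *Suppose $\dim\mathbf F\le n$.*

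1. *If $\mathcal H_n(\mathbf F)=0$, then $\mathcal H_n(\mathbf F/P)=0$.*
2. *If $|P|=p$ and $\mathcal H_n(\mathbf Z^b)=0$ for all $b$, then every $P$-invariant class in $\mathcal H_n(\mathbf F)$ maps to zero in $\mathcal H_n(\mathbf F/P)$.*

*Proof.* In this proof we use oriented chains. The projection from ordered to oriented chains has a section given by a total order on the vertices, and the composite on ordered chains is an approximation. So the homology is unchanged, and approximations and their homotopies transfer.

Put $\mathcal S=\bigcup_b\mathcal C(\mathbf Z^b)$ and $M=\mathcal C(\mathbf F)/\mathcal S$. The $r$-neighbourhood of $\mathbf Z^b$ lies in $\mathbf Z^{b+2r}$. Hence uniformly controlled maps act on $M$.

**Step 1: $M$ consists of free $\mathbb F_p[P]$-modules, and for $Q=T$ or $P$ its coinvariants are**

$$M_Q=\mathcal C(\mathbf F/Q)\Big/\bigcup_b\mathcal C(\mathbf Z^b/Q). \tag{4.2}$$

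If $x\notin Z_i^b$, every nontrivial element of $P$ moves $x$ by more than $b/|P|$, since it generates a subgroup containing $T$. Take $b\ge3r|P|$, and consider the simplices of diameter $\le r$ with a vertex outside $Z_i^b$. Each is disjoint from its nontrivial translates. Their $Q$-orbits correspond bijectively to the simplices of diameter $\le r$ in $F_i/Q$ with a vertex outside $Z_i^b/Q$.

Passing to the limit over $b$, $r$ and tails of the sequence gives (4.2). It also expresses $M_j$ as a direct limit of products of copies of $\mathbb F_p[P]$. Such a module is flat, and hence free, because $\mathbb F_p[P]$ is a local artinian ring.

**Step 2: $H_j(M_P)=0$ for large $j$.**

The augmented oriented chain complex of $F_i$ is the exterior algebra on $\mathbb F_p[F_i]$, with $\partial$ a graded derivation. Label the points of $F_i$ by elements of $P$, equivariantly on the free orbits and arbitrarily elsewhere. Write a simplex as $\bigwedge_{g\in P}\sigma_g$, where $\sigma_g$ collects the vertices labelled $g$. Define

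$$\rho'\Big(\bigwedge_g\sigma_g\Big)=\bigwedge_g(g\rho g^{-1})(\sigma_g).$$

This is a uniformly controlled approximation. It kills every simplex with more than $(n+1)|P|$ vertices. By graded commutativity, it commutes with $P$ on simplices whose vertices lie in free orbits.

Thus $\rho'$ induces an equivariant quasi-isomorphism of $M$ which vanishes in high degrees. As $M$ is a nonnegative complex of free modules, this map is an equivariant homotopy equivalence. The claim follows on taking coinvariants.

**Step 3: descending induction.**

By (4.1), $H_j(\mathcal S)=0$ for $j>n$, and $H_n(\mathcal S)$ injects into $\mathcal H_n(\mathbf F)$. So $H_j(M)=0$ for $j>n$.

Let $g$ generate $P$, and put $\omega=1-g$ and $N=\omega^{|P|-1}$. By freeness, each layer $\omega^aM/\omega^{a+1}M$ with $0\le a<|P|$ is isomorphic to $M_P$. If $H_{j+1}(M_P)=0$, it follows that $H_{j+1}(M/NM)=0$, so

$$N:H_j(M_P)\longrightarrow H_j(M)\quad\text{is injective.} \tag{4.3}$$

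Starting from Step 2, descending induction gives $H_j(M_P)=0$ for all $j>n$. Hence (4.3) also holds for $j=n$.

**Step 4: proof of (1).**

Since $\mathcal H_n(\mathbf F)=0$, the connecting map $H_n(M)\to H_{n-1}(\mathcal S)$ is injective. Each $\mathbf Z^b\to\mathbf Z^b/T$ is a uniform coarse equivalence. By (4.2) and naturality of connecting maps, $H_n(M)\to H_n(M_T)$ is therefore injective.

The composite $M_P\xrightarrow{N}M\to M_T$ is zero, because $N$ is a multiple of $\omega^{|P|/p}=1-g^{|P|/p}$. Together with (4.3), this gives $H_n(M_P)=0$.

Thus every class in $\mathcal H_n(\mathbf F/P)$ comes from some $\mathcal H_n(\mathbf Z^b/P)$. By (4.1), the family $\mathbf Z^b/T$ has dimension $\le n$ and vanishing $\mathcal H_n$. Induction on $|P|$, applied to the action of $P/T$ on this family, gives $\mathcal H_n(\mathbf Z^b/P)=0$.

**Step 5: proof of (2).**

Since $H_{n+1}(M/\omega M)=0$, the map $H_n(\omega M)\to H_n(M)$ is injective. The exact sequence

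$$0\to NM\to M\xrightarrow{\ \omega\ }\omega M\to0$$

then shows that every invariant class in $H_n(M)$ comes from $H_n(NM)$. Such a class maps to zero in $H_n(M_P)$. Finally, $\mathcal H_n(\mathbf F/P)\to H_n(M_P)$ is injective, because $\mathcal H_n(\mathbf Z^b/P)\cong\mathcal H_n(\mathbf Z^b)=0$. ∎

## 5. Automorphisms of coarse pseudomanifolds

**Theorem 5.1.** *If a graph $X$ is a coarse $n$-pseudomanifold, then the orbits of the stabiliser $(\operatorname{Aut}X)_o$ have uniformly bounded cardinality.*

*Proof.* By Lemma 2.2 there is a narrow integral approximation $\rho$ of dimension $\le n$. Let $c$ be a cocycle generating $HX^n(X;\mathbb Z)$. Lemma 2.1 gives an integral coarse cycle $z_0$ with $c(z_0)=1$.

By construction, $[c_\tau]$ is $[c]$ times the coefficient of $\tau$ in $z_0$. Hence

$$\rho w=c(w)\,z_0 \tag{5.1}$$

for every coarse $n$-cycle $w$, with any coefficients. Automorphisms of $X$ preserve $[c]$ up to sign.

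**Step 1: an invariant integral cycle.**

Theorem 3.1 gives an equivariant narrow rational approximation $\kappa$ of dimension $\le n$. For an automorphism $g$, equations (5.1) and (2.2) show that $gz_0$ is homologous to $\pm z_0$. Since $\kappa$ kills boundaries of degree $n$, we get $g\kappa z_0=\pm\kappa z_0$.

The cycle $\kappa z_0$ involves finitely many orbits of simplices. So $z=D\kappa z_0$ is integral for some integer $D\ge1$, and $c(z)=D$. If $g$ fixes a sufficiently large ball about $o$ pointwise, then $c(gz)=c(z)$, and so $gz=z$.

**Step 2: subsets with large holes.**

Suppose $Z_i\subseteq X$ misses a ball whose radius tends to infinity with $i$. We claim that $\mathcal H_n((Z_i))=0$.

Let $(w_i)$ be an $n$-cycle of this family. Choose automorphisms $u_i$ taking the centres of the missing balls to within a bounded distance of $o$. Then $c(w_i)=\pm c(u_iw_i)=0$ for large $i$. By (5.1) and (2.2), $w_i=\partial hw_i$. The claim now follows from (4.1).

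**Step 3: small $p$-automorphisms.**

A *$p$-automorphism* is an automorphism all of whose orbits have finite $p$-power cardinality. Put

$$\|g\|=\sup_x\operatorname{diam}(\langle g\rangle x)\in[0,\infty].$$

We claim that for each prime $p$ there is $r_p$ such that every $p$-automorphism fixing $B(o,r_p)$ pointwise has $\|g\|\le r_p$.

Suppose not. Choose $p$-automorphisms $g_i$ fixing $B(o,i)$ with $\|g_i\|\to\infty$. Choose a power $q$ of $p$ which does not divide $D$. After passing to a subsequence, for each $p^a\le q$ the sequence $\|g_i^{p^a}\|$ is bounded or tends to infinity. We will use that $x\mapsto\operatorname{diam}(\langle g\rangle x)$ is 2-Lipschitz.

We show that, possibly after replacing the $g_i$ by powers, the following holds.

> $(*)$ There are an integral coarse $n$-cycle $w$ and an integer $m$ with $m\nmid c(w)$ such that, for all large $i$, the image of $w$ in $X/\langle g_i\rangle$ is congruent modulo $m$ to $\partial v_i$. The simplices of the $v_i$ have a common diameter bound.

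*Case 1: $\|g_i^q\|\to\infty$.* Let $F_i$ be the fixed set of $g_i^q$. The group $P=\mathbb Z/q$ acts on it through $g_i$. These sets miss larger and larger balls, so $\mathcal H_n(\mathbf F)=0$ by Step 2.

Proposition 4.1(1) gives $\mathcal H_n(\mathbf F/P)=0$. By the exact coefficient sequences, the same holds with coefficients in $\mathbb Z/q$.

For large $i$ the cycle $z$ is $g_i$-invariant. A simplex not contained in $F_i$ has an orbit of cardinality divisible by $q$. So, modulo $q$, the image of $z$ in $X/\langle g_i\rangle$ is supported in $F_i/P$. This proves $(*)$ with $w=z$ and $m=q$.

*Case 2: $\|g_i^q\|$ is bounded.* Replace the $g_i$ by a fixed power so that $\|g_i\|\to\infty$ and $\|g_i^p\|\le C$ for some $C$. Put $F_i=X/\langle g_i^p\rangle$ and $P=\mathbb Z/p$. The maps $X\to F_i$ are uniform coarse equivalences, so $\dim\mathbf F\le n$.

On the preimage of $Z_i^b$, the $g_i$-orbits have diameter at most $b+C$. These preimages therefore miss larger and larger balls. Step 2 gives $\mathcal H_n(\mathbf Z^b)=0$.

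For large $i$ we have $c(g_iz_0-z_0)=0$, so $g_iz_0-z_0=\partial h(g_iz_0-z_0)$. Hence $z_0$ defines an invariant class in $\mathcal H_n(\mathbf F)$. Proposition 4.1(2) proves $(*)$ with $w=z_0$ and $m=p$.

*The contradiction.* Let $r$ bound the diameters of the simplices of $w$ and the $v_i$. Choose $\ell$ so that every simplex of diameter $\le r$ on which $c$ is nonzero lies in $B(o,\ell)$.

For $i\ge\ell+r$, the quotient map identifies $B(o,\ell+r)$ isometrically with the corresponding ball of $X/\langle g_i\rangle$, and sends no other point into that ball. Lift the part of $v_i$ in this ball to a finite chain $v'$ in $X$. Then $w$ and $\partial v'$ agree modulo $m$ on $B(o,\ell)$. Therefore

$$c(w)\equiv c(\partial v')=0\pmod m,$$

contrary to $(*)$. This proves the claim.

**Step 4: conclusion.**

Let $\Delta$ bound the vertex degrees. If $g$ fixes $B(o,r)$ pointwise, then $g^{\Delta!}$ fixes $B(o,r+1)$. So, for $g$ fixing $o$, the closure of $\langle g\rangle$ is a product of procyclic pro-$p$ groups with $p\le\Delta$.

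Take $r\ge r_p$ for all these primes. An automorphism fixing $B(o,r)$ is a product of $p$-automorphisms fixing that ball, one for each $p\le\Delta$. By Step 3 it moves every vertex by at most $\sum_{p\le\Delta}r_p$. The pointwise stabiliser of $B(o,r)$ therefore has orbits of bounded cardinality. It has finite index in $(\operatorname{Aut}X)_o$, so the theorem follows. ∎

## 6. Passing to the quotient space

The next proposition is a chain-level counterpart of Margolis's Künneth theorem for coarse bundles [M1, §4]. It supplies the finite-dimensional approximation that we need on the base.

Let $E$ be a space, $X$ a graph, and $\pi:E\to X$ a coarsely Lipschitz surjection. For finite nonempty $B\subseteq X$ put $E_B=\pi^{-1}(B)$, and put $F=E_{\{o\}}$.

**Proposition 6.1.** *Assume that:*

1. *every $E_B$ is at finite Hausdorff distance from $F$;*
2. *every $E_B$ has a narrow approximation $\rho_B$ over $R$ of dimension $\le k$, with bounds depending only on $\operatorname{diam}B$;*
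3. *$HX^k(F;R)$ admits a linear surjection onto $R$.*

*Then $HX^j(X;R)$ is a direct summand of $HX^{j+k}(E;R)$ for every $j\ge0$. If $E$ has a narrow approximation of dimension $\le n$, then $X$ has one of dimension $\le n-k$. In particular, if $R=\mathbb Z$ and $E$ is a coarse $PD^n$ space, then $X$ is a coarse $PD^{n-k}$ space.*

*Proof.* By Lemma 2.1 there are a coarse $k$-cocycle $a$ and a coarse $k$-cycle $\alpha$ on $F$ with $a(\alpha)=1$. Let $\mathcal E_*$ be the complex of coarse chains of $E$ supported in some $E_B$. Controlled maps on $E$ preserve it.

*The transfer $t:C_j(X)\to\mathcal E_{j+k}$.* Let $\alpha_x$ be the image of $\alpha$ under a nearest-point map $F\to E_{\{x\}}$, and put $t(x)=\rho_{\{x\}}\alpha_x$. For a simplex $\sigma$ of degree $j\ge1$ with vertex set $B$, put

$$t(\sigma)=h_B\,t(\partial\sigma),$$

where $h_B$ is the homotopy (2.1) for $\rho_B$.

We have $\rho_Bt(\partial\sigma)=0$. For $j\ge2$ this holds by degree. For $j=1$ it holds by (2.2), since $t(x)$ and $t(y)$ are homologous in $E_{\{x,y\}}$. Hence $\partial t=t\partial$, inductively. The chain $t(\sigma)$ lies in $E_B$, and its simplices have diameter bounded in terms of $j$ and $\operatorname{diam}\sigma$.

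*Integration along the fibre $s:\mathcal E_{j+k}\to C_j(X)$.* Let $\nu:E\to F$ be a nearest-point map. It has bounded displacement on each $E_B$. Put

$$s(e_0,\dots,e_{k+j})=(-1)^{kj}\,a(\nu e_0,\dots,\nu e_k)\,(\pi e_k,\dots,\pi e_{k+j}).$$

Only finitely many simplices of a given diameter bound in $E_B$ have nonzero image. So $s$ is well defined, and the usual cap product formula shows that it is a chain map.

In degree $k$, the augmentation of $s(w)$ is $a(\nu_*w)$. This equals $1$ on every cycle homologous to $\alpha$ in $\mathcal E$. It follows that $st$ is an approximation on $X$.

The support properties of $s$ and $t$ show that precomposition with either map preserves coarse cochains. By (2.1), $t^*s^*$ is the identity on $HX^j(X;R)$. This proves the first assertion.

Now let $\rho$ be a narrow approximation on $E$ of dimension $\le n$. Then $s\rho t$ is controlled and narrow, and it vanishes above degree $n-k$. It preserves the augmentation because $\rho t(x)$ is homologous to $\alpha$ in $\mathcal E$. This proves the second assertion.

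If $E$ is a coarse $PD^n$ space, then $X$ has finite type. Its cohomology vanishes outside degree $n-k$, where it is $0$ or $\mathbb Z$. By Lemma 2.2 it is not zero. ∎

**Coset graphs.** Let $G$ be a locally compact group, possibly discrete, generated by a compact symmetric identity neighbourhood $S$. Let $H$ be an open commensurated subgroup. Join distinct cosets $gH$ and $g'H$ when $g^{-1}g'\in HSH$. Since $HSH$ is a finite union of left cosets of $H$, this makes $X=G/H$ a locally finite vertex-transitive graph.

If $G$ is discrete, put $E=G$. In general, choose a maximal subset of $H$ with pairwise word distances at least $2$, translate it into each coset, and let $E$ be the union. Haar measure bounds the number of points of each translate in a ball, and a ball meets boundedly many cosets. So $E$ is a space, coarsely equivalent to $G$.

The projection $E\to X$ satisfies hypothesis (1), because $H$ is commensurated. There are finitely many $G$-orbits of subsets $B\subseteq X$ of a given diameter. So hypothesis (2) holds whenever $H$ is coarsely equivalent to a space with a narrow approximation of dimension $\le k$.

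## 7. Proofs of the main theorems

We use the theorem of Schlichting and Bergman–Lenstra [BL]: *if the indices $[H:H\cap gHg^{-1}]$, for $g\in G$, are bounded, then $H$ is commensurable with a normal subgroup of $G$.*

**Lemma 7.1.** *If the coset graph $G/H$ is a coarse pseudomanifold, then $H$ is commensurable with an open normal subgroup of $G$.*

*Proof.* The indices above are the cardinalities of the $H$-orbits on $G/H$. They are bounded by Theorem 5.1. Let $N$ be the resulting normal subgroup. The closure of $N\cap H$ has finite index in $H$, so it is open. It also has finite index in $\overline N$. Thus $\overline N$ is as required. ∎

**Proof of Theorem C.** Suppose a totally disconnected group $G$ acts with compact open stabilisers on a graph $X$ which has a narrow rational approximation of dimension $\le m$. Permutation modules with compact open stabilisers are projective discrete $\mathbb QG$-modules [CW, Proposition 3.2]. So $C_*(X;\mathbb Q)$ is a projective resolution of $\mathbb Q$. By Theorem 3.1, the identity of $\mathbb Q$ lifts to an equivariant self-map of this resolution which vanishes above degree $m$. Hence

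$$\operatorname{cd}_{\mathbb Q}G\le m. \tag{7.1}$$

For (1), apply (7.1) to a Cayley graph, using (F1) and (F2). Type $FP_\infty(\mathbb Q)$ is a quasi-isometry invariant (see [M1, §§2–3]). Together with finite dimension, it gives type $FP(\mathbb Q)$.

For (2), put $n=\operatorname{cd}_{\mathbb Q}\Gamma$ and $k=\operatorname{cd}_{\mathbb Q}H$. Since $H^k(H;\mathbb QH)\neq0$, Proposition 6.1 applies over $\mathbb Q$ to the coset graph. By (7.1), the group $G=\Gamma/\!\!/H$ has dimension $m\le n-k$.

Conversely, take a projective resolution of $\mathbb Q$ of length $m$ by discrete $\mathbb QG$-modules. Each term is a summand of a direct sum of modules $\mathbb Q[G/V]$ with $V$ compact open. As $\Gamma$ has dense image, $G/V=\Gamma/H'$ with $H'$ commensurable with $H$. So each term has projective dimension at most $k$ over $\mathbb Q\Gamma$. Therefore $n\le m+k$. ∎

**Proof of Theorem A.** By [M1, Theorem 7.3], $H$ is a virtual $PD^k$ group. By (F1), (F2) and Proposition 6.1, the coset graph $X=\Gamma/H$ is a coarse $PD^{n-k}$ space. Lemma 7.1 gives the normal subgroup $N$.

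The group $Q=\Gamma/N$ is quasi-isometric to $X$. It is of type $FP_\infty$ because $\Gamma$ and $N$ are [Bi, Proposition 2.7], and $\operatorname{cd}_{\mathbb Q}Q=n-k$ by Theorem C. By (F2), $H^*(Q;\mathbb QQ)=H^*(Q;\mathbb ZQ)\otimes\mathbb Q$ is one-dimensional and concentrated in degree $n-k$. So $Q$ is a $PD^{n-k}$ group over $\mathbb Q$. ∎

**Proof of Theorem B.** For (1), choose a compact open subgroup $H$. The coset graph $G/H$ is quasi-isometric to $G$. By Lemma 7.1, $H$ is commensurable with an open normal subgroup, which is therefore compact.

For (2), let $H$ be the preimage of a compact open subgroup of $G/G^\circ$. It is open, commensurated and almost connected. We use two parts of the structure theory of almost connected locally compact groups [MZ]:

- Such a group has a largest compact normal subgroup, and the quotient is a Lie group.
- It acts properly and transitively by isometries on a Riemannian manifold diffeomorphic to some $\mathbb R^k$.

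This manifold is homogeneous, so it is uniformly contractible and has a triangulation of bounded geometry [At]. By (F3), $H$ is coarsely equivalent to a space with a narrow approximation of dimension $\le k$ and with $HX^k\cong\mathbb Z$.

Proposition 6.1 shows that $G/H$ is a coarse PD space. Lemma 7.1 gives an open normal subgroup $H_1$ commensurable with $H$, so $H_1$ is almost connected. Its largest compact normal subgroup $W$ is characteristic in $H_1$, hence normal in $G$. The group $G/W$ contains the open Lie subgroup $H_1/W$, so it is a Lie group. ∎

**Proof of Corollary D.** Let $\Gamma$ be of type FP and let $A$ be an abelian normal subgroup. Then $A$ is torsion-free of finite rank $r$. Choose $H\cong\mathbb Z^r$ in $A$.

If $A$ is the centre, $H$ is normal in $\Gamma$. If instead $\Gamma$ is a PD group, note that $H$ is commensurated, because any two finitely generated subgroups of full rank in $A$ are commensurable. Theorem A gives a normal subgroup $N$ commensurable with $H$, and we replace $H$ by $N\cap A$. In both cases $H$ is now finitely generated, abelian and normal, and $A/H$ is locally finite.

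The group $\Gamma/H$ is of type $FP_\infty$ [Bi, Proposition 2.7], and it has finite rational cohomological dimension by Theorem C. Kropholler [K1] proved that a group with these two properties has a bound on the orders of its finite subgroups. Hence $A/H$ is finite, and $A$ is finitely generated. ∎
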